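\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\def\HH{\mathbb{H}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}

\title{\large\bfseries SIMPLICIAL STRUCTURES OF HYPERBOLIC 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mijatovi\'c bounded the number of Pachner moves between two triangulations of a knot complement, and of many other Haken 3-manifolds, by a tower of exponentials of exponential height. We prove that a tower of fixed height suffices for every orientable hyperbolic 3-manifold of finite volume, whether or not it is Haken. This settles the orientable hyperbolic case of Kuperberg's conjecture on mutual refinements. The same bound follows for all knot complements and for all closed orientable irreducible 3-manifolds that are not Seifert fibred.
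\end{abstract}

\section{INTRODUCTION}

This paper estimates how far apart two triangulations of one 3-manifold can be, without assuming that the manifold contains an incompressible surface. Distance is measured with the following operations.

\begin{defin}
A \emph{Pachner move} replaces a part of a triangulation that is a copy of $j$ tetrahedra of $\partial\Delta^4$, where $1\le j\le4$, by the other $5-j$. If there is boundary, we may also attach or remove a tetrahedron so as to make the analogous two-dimensional move on it.
\end{defin}

Any two triangulations of a compact 3-manifold are related by these moves \cite{Pa}. Mijatovi\'c found explicit bounds on their number for $S^3$ \cite{M1}, for Seifert fibred spaces with boundary \cite{M2}, for fibre-free Haken manifolds \cite{M3} and for knot complements \cite{M4}. In the last two cases the bound for $t$ tetrahedra is a tower of exponentials of height $2^{200t}$. Coward and Lackenby \cite{CL} derived from this work a bound on Reidemeister moves, and Lackenby \cite{La} has since given a polynomial bound on Reidemeister moves for each fixed link. Kalelkar and Phanse \cite{KP} bounded the distance between two \emph{geometric} triangulations. For arbitrary triangulations of a non-Haken hyperbolic manifold we know of no earlier explicit bound.

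All 3-manifolds in this paper are orientable. A compact 3-manifold is \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume.

\begin{thm}\label{thm:moves}
There is an absolute constant $k$ with the following property. Let $M$ be a hyperbolic 3-manifold, a knot complement, or a closed irreducible 3-manifold that is not Seifert fibred. If $P$ and $Q$ are triangulations of $M$ with $p$ and $q$ tetrahedra, then at most $e^k(p)+e^k(q)$ Pachner moves turn $P$ into a triangulation isomorphic to $Q$.
\end{thm}

Here $e^k$ is the $k$-th iterate of $e(x)=2^x$. We do not compute $k$; the point is that it depends on neither the manifold nor the triangulations.

Kuperberg \cite{Ku} proved that the homeomorphism problem for closed oriented 3-manifolds can be solved in elementary recursive time. In the hyperbolic case his algorithm only produces a homotopy equivalence. He conjectured that a mutual refinement of any two triangulations of a closed 3-manifold can also be computed in elementary time \cite[conjecture 9.3]{Ku}, and singled out the hyperbolic case as the one that remained. Theorem~\ref{thm:moves} proves that case, since the moves can be found by exhaustive search. The route proposed in \cite{Ku} needs an elementary bound on the degree of a Haken cover. Our argument does not use the virtual Haken theorem at all.

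Its main new ingredient is theorem~\ref{thm:fill}, a uniform bound on the Dehn function of a triangulated closed hyperbolic manifold. This allows us to make Gabai's insulator construction \cite{G2} effective.

Section~\ref{sec:main} states the main theorem, derives theorem~\ref{thm:moves} and outlines the proof. Section~\ref{sec:hyp} collects estimates on hyperbolic structures and section~\ref{sec:cusp} treats manifolds with cusps. Theorem~\ref{thm:fill} is proved in section~\ref{sec:fill}. The last two sections complete the closed case.

\section{THE MAIN THEOREM}\label{sec:main}

After two derived subdivisions all triangulations are simplicial. Subdivisions are always linear.

\begin{thm}\label{thm:main}
There is an absolute constant $k$ with the following property. Let $P$ and $Q$ be triangulations of a hyperbolic 3-manifold, each with at most $n$ tetrahedra. Then, after an isotopy of $Q$, they have a common subdivision with at most $e^k(n)$ tetrahedra.
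\end{thm}

We call a quantity \emph{bounded} if it is at most $e^k(n)$ for some absolute $k$. A statement with bounded hypotheses and a bounded conclusion means that the second bound is a tower of fixed height in the first. The letter $B$ denotes bounded quantities and $C$ denotes absolute constants; both may change from line to line. A step that costs an exponential may be iterated only an absolute number of times. A step that costs a polynomial may be iterated boundedly often.

A polyhedron is \emph{$P$-bounded} if it is a subcomplex of a subdivision of $P$ of bounded size. A homeomorphism is \emph{bounded} if it is simplicial for subdivisions of bounded size. Two subdivisions of one triangulation have a common subdivision of polynomial size. Hence a composite of boundedly many uniformly bounded homeomorphisms is bounded.

Given two triangulations $P$ and $Q$, we call a polyhedron $A$ \emph{controlled} if it is bounded in both and the identity $(A,P)\to(A,Q)$ is bounded. To \emph{control} $A$ is to arrange this by an isotopy of $Q$.

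We use three standard facts.
\begin{itemize}
\item A bounded homeomorphism between the boundaries of boundedly triangulated discs or 3-balls has a bounded extension. For balls this follows from \cite{M1} by coning.
\item Two isotopic bounded homeomorphisms of a surface $S$ are the ends of a bounded homeomorphism of $S\times I$.
\item A bounded subdivision can be reached by boundedly many Pachner moves. One turns the subdivided tetrahedra into cones, then the triangles, then the edges; see \cite{M1,M2,KP}.
\end{itemize}

The next proposition contains all the normal surface theory we need. Surfaces are two-sided.

\begin{prop}\label{prop:normal}
Let $X$ be a compact 3-manifold with a triangulation of bounded size $t$.
\begin{itemize}
\item[(a)] A bounded system of spheres cuts $X$ into punctured irreducible manifolds. If $X$ is irreducible, a bounded system of discs cuts it into balls and $\partial$-irreducible manifolds. If it is also $\partial$-irreducible, with empty or toral boundary, its JSJ tori are isotopic to a bounded surface.
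\item[(b)] If $X$ is hyperbolic, an incompressible $\partial$-incompressible surface with bounded $|\chi|$, all of whose components have $\chi<0$, is isotopic to a bounded surface.
\item[(c)] Suppose $X$ is irreducible, $\partial X\neq\emptyset$ and $\ZZ^2\not\subset\pi_1X$. Let $S$ be an incompressible surface without sphere components; discs are allowed. If $\partial S$ and $|\chi(S)|$ are bounded, then $S$ is isotopic rel $\partial S$ to a bounded surface. Any closed such $S$ can be isotoped so that each component $F$ has at most $2^{Ct}|\chi(F)|$ normal discs.
\end{itemize}
\end{prop}

\begin{proof}
For (a) see \cite{JT,M3}. In (b) and (c) suppose first that the surface is connected. Give it least weight and write it as a sum of fundamental surfaces, each of size at most $2^{Ct}$ \cite{HLP}. The summands are incompressible and $\partial$-incompressible, and none is a sphere or a projective plane (\cite{JO}, \cite[theorem 4.1.36]{Mat}). In (b) they all have $\chi<0$ (\cite[section 6.3]{Mat}, \cite{M3,M4}), which bounds their number.

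In (c), if $\partial S\neq\emptyset$, first subdivide so that $\partial S$ meets each triangle in at most one normal arc, and use the 1-skeleton of $\partial X$ as boundary pattern. The number of summands with boundary is at most the length of $\partial S$. The closed ones have $\chi<0$, so their number is bounded too.

Finally, least weight representatives of disjoint surfaces can be chosen disjoint \cite{JR}.
\end{proof}

We call the discs in (a) a \emph{complete} system.

\begin{lem}\label{lem:discs}
Let $X$ be as in (c), with two bounded triangulations for which $\partial X$ is controlled. An isotopy rel $\partial X$ controls a complete system of discs and the balls it cuts off. In particular it controls $X$ if $X$ is a handlebody.
\end{lem}

\begin{proof}
Choose $P$-bounded discs by (a) and make them $Q$-bounded by (c). Then extend boundedly over the discs and the balls, and apply Alexander's trick.
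\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:moves}, given theorem~\ref{thm:main}]
It suffices to find a bounded homeomorphism $(M,P)\to(M,Q)$. For the solid torus this follows from proposition~\ref{prop:normal}(a) and lemma~\ref{lem:discs}. Otherwise make the JSJ tori bounded in both triangulations, and apply theorem~\ref{thm:main} to the hyperbolic pieces. For a Seifert piece, two bounded triangulations that agree on the boundary are related rel boundary by boundedly many moves \cite[theorem 1.1]{M2}. So we need only show that the identity of each JSJ or boundary torus is isotopic to a bounded map.

This is already known if the torus meets a hyperbolic piece. Otherwise it is enough to find two distinct slopes that are bounded in both triangulations. The twisted $I$-bundle over the Klein bottle supplies two by itself, namely the eigenvectors of its covering involution, which are found by linear algebra. Any other Seifert piece except $T^2\times I$ supplies its fibre, which is the slope of a vertex annulus \cite[section 2]{M2}. The fibres on the two sides of a JSJ torus differ. On the boundary of a knot complement the fibre differs from the longitude.

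There remain torus bundles with Anosov monodromy. Here the identity of the fibre conjugates two bounded matrices. Their axes in the Farey tree have bounded translation length and pass boundedly close to the base vertex. So the conjugating matrix becomes bounded after an isotopy around the bundle.
\end{proof}

Here is the plan for theorem~\ref{thm:main}. If $M$ has cusps, we control a hierarchy whose length is an absolute constant. Normal surface theory bounds each surface, and hyperbolic geometry compares the two triangulations induced on it.

If $M$ is closed, it is then enough to isotope one fixed geodesic to a bounded curve in each triangulation. Gabai locates such a geodesic by means of least area planes. To estimate these we must know that short null-homotopic loops in $P$ span small discs. We prove this in a finite cover, by drilling out a succession of knots and applying the cusped case to their exteriors.

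The method says nothing about closed Seifert fibred spaces, and we make no claim for them.

\section{HYPERBOLIC STRUCTURES}\label{sec:hyp}

Let $M$ be hyperbolic, with group $\Gamma$ and a bounded triangulation $P$. Fix $o\in\HH^3$. Estimates like (a) and (b) below appear in \cite{Ku,Sc}.

\begin{lem}\label{lem:geom}
\begin{itemize}
\item[(a)] After conjugation, the edge generators of $\Gamma$ are matrices of bounded height over a number field of bounded degree. There is an equivariant $B$-Lipschitz map $f_P:\widetilde M\to\HH^3$, straight on simplices, which sends the base vertex to $o$.
\item[(b)] The thick part has bounded diameter, and closed geodesics have length at least $1/B$.
\item[(c)] If $a,b\in\Gamma$ do not commute, the points moved a given bounded distance or less by both form a set of bounded diameter. This set lies at bounded distance from $\Gamma o$.
\end{itemize}
\end{lem}

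\begin{proof}
(a) Lift the holonomy to $SL_2(\CC)$. Write down the triangle relations and the conditions that peripheral generators have trace $\pm2$. Of two non-commuting generators, require one to be upper triangular with corner entry $1$ and the other to be lower triangular. By local rigidity the holonomy gives an isolated solution of this bounded integer system. Its degree and height are bounded by the arithmetic B\'ezout theorem. Send the vertices of a lifted maximal tree near $o$ and extend.

(b) Coning the boundary tori to their cusps extends $f_P$ to a proper map of degree one, which is onto. Each lifted boundary point is moved a bounded distance by a parabolic fixing its cusp, so the coning rays enter the cusps in bounded time. Thus the complement of the cusps has bounded diameter. This bounds the radii of the Margulis tubes, and so bounds the lengths of their cores from below.

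(c) Deep in the thin part, all elements with a given bound on displacement commute. So our set is boundedly close to the thick part, and the injectivity radius on it is at least $1/B$. The set is convex. If it contains a segment of great length $s$, then $[a,b]$ moves the midpoint by at most $Be^{-s/C}$. Hence $s$ is bounded.
\end{proof}

\begin{lem}\label{lem:closed}
Suppose that $M$ is closed.
\begin{itemize}
\item[(a)] The word length of $g\in\Gamma$ is at most $B(d(o,go)+1)$.
\item[(b)] For bounded $R$, there is a regular cover of bounded degree with injectivity radius at least $R$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $D$ be a connected fundamental union of tetrahedra, with $f_P(D)\subset B(o,L)$ and $L$ bounded. Use the generators $g$ for which $gD$ meets $D$. Boundedly many elements move $o$ by at most $8L$. So there is a bounded $\ell\geq1$ such that none of them has word length in $(\ell,2\ell]$.

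Put $\Omega(y)=\{g:d(go,y)\le3L\}$. If $d(y,y')\le L$, then $|g^{-1}g'|\le\ell$ is an equivalence relation on $\Omega(y)\cup\Omega(y')$. For a class $c\subset\Omega(y)$, the boundary of the chain $f_P(\sum_{g\in c}gD)$ misses $B(y,2L)$, so the chain has a degree over this ball. These degrees add up to $\pm1$. The relation matches the classes of non-zero degree at $y$ bijectively with those at $y'$. They therefore form a non-empty $\Gamma$-equivariant covering of $\HH^3$ with boundedly many sheets.

After translation, some sheet contains the class of the identity at some point $y$. If $g$ stabilises this sheet, then following it from $y$ to $gy$ gives $|g|\le\ell(d(y,gy)/L+2)$. The stabiliser has bounded index, so it has coset representatives of bounded length. This proves (a).

(b) By (a), the elements $g\ne1$ moving $o$ at most $2R+2\,\mathrm{diam}\,M$ are boundedly many matrices of bounded height. Reduce modulo a prime of bounded norm which divides no denominator and sends none of them to $\pm1$.
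\end{proof}

\section{MANIFOLDS WITH CUSPS}\label{sec:cusp}

\begin{thm}\label{thm:cusp}
Theorem~\ref{thm:main} holds for manifolds with non-empty boundary.
\end{thm}

In the next two lemmas $N$ is a hyperbolic manifold, possibly closed, with group $\Gamma$ and bounded triangulations $P$ and $Q$. We take $f_P$ and $f_Q$ to be equivariant for the same holonomy. The first lemma is an effective form of Thurston's interpolation of pleated surfaces \cite{Th,Ca}.

\begin{lem}\label{lem:mark}
Let $S\subset N$ be a compact connected orientable $\pi_1$-injective surface with $\chi(S)<0$, not necessarily properly embedded, which is bounded in both triangulations. Suppose no non-peripheral simple closed curve of $S$ is parabolic. If $H=\pi_1S$ is not a virtual fibre group, the identity $(S,P)\to(S,Q)$ is isotopic to a bounded homeomorphism. If $S$ is a fibre of $N$, this holds after composing with a power of the monodromy.
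\end{lem}

\begin{proof}
Mark one point on each component of $\partial S$, or a single point if $S$ is closed. Choose a $P$-bounded and a $Q$-bounded generalised triangulation of $S$ with these vertices. They are related by flips \cite{Ha}.

Start from $f_P|S$ and straighten it on the first triangulation. Move the vertices along geodesics to their $f_Q$-positions. Realise each flip by pushing across a straight tetrahedron, and finally deform to $f_Q|S$. Straight triangles have area at most $\pi$ and displacement functions are convex. So the area and the boundary length stay bounded throughout this homotopy, however long it is.

Smooth the homotopy and add a small background metric to the induced metrics. At both ends interpolate to a bounded multiple of the simplicial metric on $S$. We obtain a path $m_u$, $0\le u\le1$, of metrics with bounded area and boundary length, for which the maps to $N$ are 1-Lipschitz.

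Attach flat half-infinite cylinders to $\partial S$, and let $\sigma_u$ be the complete hyperbolic metric in the resulting conformal class. By the Schwarz lemma, any part of the surface at bounded $\sigma_u$-distance from the complement of the cusps extends only a bounded modulus into the cylinders. It therefore has bounded $m_u$-area.

A non-peripheral simple curve has $m_u$-length at least $1/B$. By the length--area inequality and the collar lemma, $\sigma_u$ has no closed geodesic shorter than $1/B$. Its thick part thus has bounded diameter. Choose $o_u\in\HH^2$ over the thick part, and a generating set $A_u\subset H$ of bounded size and bounded displacement at $o_u$. Call two generating sets \emph{adjacent} if, after conjugation in $H$, each consists of words of bounded length in the other. For nearby parameters the sets $A_u$ are adjacent, with a uniform bound.

Pick $x$ and $x'$ at random in the unit disc about $o_u$. By the area bound, the $\sigma_u$-geodesics from $x$ to $x'$ and to $ax'$, for $a\in A_u$, have bounded expected $m_u$-length. So the elements of $A_u$ are represented by loops of bounded $m_u$-length at one point. At $u=0,1$ this and the Schwarz lemma show that $A_0$ and $A_1$ are adjacent to the edge generators of $(S,P)$ and $(S,Q)$. For every $u$, it shows that $A_u$ moves some point of $\HH^3$ a bounded distance. By lemma~\ref{lem:geom}, the sets $A_u$ fall into boundedly many $\Gamma$-conjugacy classes.

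An element conjugating one of these sets to another normalises $H$. If $H$ is not a virtual fibre group, it is geometrically finite \cite{Ca,CG} and has finite index in its normaliser. This index divides $\chi(S)$. So there are boundedly many $H$-conjugacy classes. Deleting repetitions gives a chain of adjacent sets of bounded length from $A_0$ to $A_1$. The identity of $S$ therefore induces an outer isomorphism given by bounded words, and so is isotopic to a bounded homeomorphism.

If $S$ is a fibre, we delete repetitions up to $\Gamma$-conjugacy instead. Conjugation by $\Gamma$ acts by powers of the monodromy.
\end{proof}

\begin{lem}\label{lem:annulus}
Let $A\subset N$ be a $\pi_1$-injective annulus, bounded in both triangulations. Suppose each component of $\partial A$ lies in a controlled connected polyhedron with non-abelian image in $\Gamma$. Then the identity of $A$ is isotopic rel $\partial A$ to a bounded homeomorphism.
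\end{lem}

\begin{proof}
Let $x\in\widetilde N$ lie over $\partial A$. The same two non-commuting elements move both $f_P(x)$ and $f_Q(x)$ a bounded distance. By lemma~\ref{lem:geom}(c) these two points are boundedly close to each other and to the thick part.

A $P$-bounded spanning arc of $A$ is homotopic rel endpoints to $c^j\beta$, where $c$ is a boundary curve and $\beta$ is a $Q$-bounded arc. The $f_Q$-images of the ends of its lift are boundedly close. So $c^j$ moves $f_Q(x)$ a bounded distance, and $j$ is bounded.
\end{proof}

Short hierarchies go back to Haken. We need one of bounded size.

\begin{lem}\label{lem:short}
Let $X$ be as in proposition~\ref{prop:normal}(c), $\partial$-irreducible and not a ball. There is a bounded closed incompressible surface $F\subset X$ with the following property. Each piece $Z$ of $X$ cut along $F$ contains a bounded connected non-separating incompressible surface $S_Z$, and cutting $Z$ along $S_Z$ and a complete system of discs leaves only balls and products $(\text{closed surface})\times I$.
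\end{lem}

\begin{proof}
We enlarge $F$ one component at a time, starting from the empty set. Put the current $F$ in the position given by proposition~\ref{prop:normal}(c). A piece $Z$ whose boundary has total genus $g$ is then triangulated with at most $Bg$ simplices, where $B$ does not depend on $F$. Its first Betti number $\beta$ is at least $g$.

Let $E$ be the number of edges of $Z$ outside a maximal tree. Cocycles vanishing on the tree are the zeros of $E-\beta$ linear forms, each with at most three terms. Consider cochains with values in $\{0,\dots,h\}$. There are $(h+1)^E$ of them, and the forms take at most $(3h+3)^{E-\beta}$ values on them. For $h=\lceil3^{E/\beta}\rceil$ two cochains give the same values. Their difference is a non-zero cocycle with entries at most $h$, and $h$ is bounded independently of $F$.

Compress the dual surface and keep a non-separating component $S_Z$. Both $|\chi(S_Z)|$ and the length of $\partial S_Z$ are at most $Bg$. Cut $Z$ along $S_Z$ and a complete system of discs. If some boundary component of positive genus in the result is not parallel to a component of $\partial Z$, add it to $F$ and start again.

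Each addition multiplies the total genus of $F\cup\partial X$ by at most a fixed $B$. By Kneser--Haken finiteness there are boundedly many additions. So the final $F$ and $S_Z$ can be made bounded.

At the end, let $Z'$ be a remaining piece other than a ball. All its boundary components are parallel into $\partial Z$. Either $Z'$ lies in a collar, and is a product, or it carries all the homology of $Z$. The latter is impossible because $Z'$ misses $S_Z$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:cusp}]
\emph{Step 1.} By linear algebra there is a bounded integer cocycle whose class is non-zero on every boundary torus of $M$. Consider the Thurston norm minimising surfaces dual to it all of whose components have $\chi<0$. Let $S_0$ be one with the most boundary curves. Then $|\chi(S_0)|$ is bounded.

Suppose that a non-peripheral curve of $S_0$ is parabolic. The annulus theorem gives an embedded annulus from such a curve to $\partial M$, with interior disjoint from $S_0$. Surgery along it preserves the class and the norm, and adds two boundary curves. This contradicts the choice of $S_0$.

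If a component of $S_0$ is a virtual fibre, then it is a fibre or it splits $M$ into twisted $I$-bundles, and all other components are parallel to it. The second case would make the class zero. In the first we discard the other components.

Proposition~\ref{prop:normal}(b) and lemma~\ref{lem:mark} now control $S_0$; a power of the monodromy is realised by an isotopy of $M$. Lemma~\ref{lem:annulus} controls the annuli of $\partial M-\partial S_0$.

\emph{Step 2.} Cut along $S_0$. Since $S_0$ meets every cusp, the groups of the pieces contain no $\ZZ^2$. By lemma~\ref{lem:discs} we are left with $\partial$-irreducible pieces $X$ whose boundaries are controlled.

To each boundary component of $X$, of genus $g$, glue a manifold with totally geodesic boundary of genus $g$ and $Cg$ tetrahedra \cite{FMP}. Use a bounded gluing map, and the same one for both triangulations. The result $N$ is closed, Haken and atoroidal, hence hyperbolic. No surface in $X$ is a virtual fibre of $N$, for otherwise the attached manifolds would be finitely covered by products. So lemmas~\ref{lem:mark} and~\ref{lem:annulus} apply in $N$.

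\emph{Step 3.} Choose $F$ and the $S_Z$ by lemma~\ref{lem:short}, using $P$. Proposition~\ref{prop:normal}(c) makes $F$ bounded in $Q$, and lemma~\ref{lem:mark} controls it.

Each $\partial S_Z$ is now controlled, so proposition~\ref{prop:normal}(c) makes $S_Z$ bounded in $Q$ by an isotopy rel $\partial Z$. If $S_Z$ is an annulus, lemma~\ref{lem:annulus} controls it. Otherwise lemma~\ref{lem:mark} controls it away from a collar of its boundary, and lemma~\ref{lem:annulus} controls the collar. After lemma~\ref{lem:discs} only products remain.

\emph{Step 4.} In each product choose a bounded connected non-separating incompressible surface, as in the proof of lemma~\ref{lem:short}, and control it as in step 3. It meets every surface isotopic to a level, so its complement is a handlebody. Lemma~\ref{lem:discs} finishes the proof.

In each step all the pieces are treated simultaneously, so the number of exponentials is absolute.
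\end{proof}

\section{FILLING LOOPS}\label{sec:fill}

\begin{thm}\label{thm:fill}
Let $P$ be a bounded triangulation of a closed hyperbolic manifold $M$. Every null-homotopic edge loop of bounded length has a null-homotopy with boundedly many triangles.
\end{thm}

We work in a regular cover $N$ of degree $d$, with lifted triangulation $\hat P$. The degree will be bounded but large. We shall construct a sequence of knots, each meeting certain null-homotopies about half as often as the one before. We have no bound on the length of this sequence. However, every knot exterior will be dominated by the exterior of a short polygon in $\hat P$. This confines the sequence to a set of bounded size, in which it can be shortened.

\begin{lem}\label{lem:cycle}
There is $\varepsilon=B(\log d)/d$, with $B$ independent of $d\geq2$, for which the following holds. Let $N^*$ be homeomorphic to $N$, and let $Y_0\subset N^*$ be a triangulated submanifold whose complement is a possibly empty union of solid tori. Then one can choose a random simple cycle in the dual graph of $Y_0$, non-trivial in $\pi_1N^*$, so that each edge is used with probability at most $\varepsilon$.
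\end{lem}

\begin{proof}
Homotope a homeomorphism $N^*\to N$ to a map $\Phi$ that is straight on simplices. In doing so, send the vertices of each lifted solid torus to the axis of its stabiliser, or to one point if the stabiliser is trivial. The solid tori then have images of dimension at most one.

The volume of $N$ is at most $Bd$. So $N$ contains a homotopically non-trivial geodesic polygon with at most $B\log d$ sides, each of length at most one. Move its vertices independently at random in unit balls, and apply a random deck transformation of $N\to M$. Call the result $\alpha$. A ball of radius $3$ in $\HH^3$ covers $M$ with bounded multiplicity. Hence the expected number of intersections of $\alpha$ with a surface of area at most $\pi$ is at most $B(\log d)/d$.

Almost surely $\Phi^{-1}(\alpha)$ is a closed 1-manifold in $Y_0$. As $\Phi$ has degree one, some component is non-trivial in $\pi_1N^*$. It follows a closed path in the dual graph, and this path contains a non-trivial simple cycle. The cycle uses an edge only if $\alpha$ meets the straight image of the dual triangle.
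\end{proof}

Fix an absolute $c>0$ so small that any $d^c$ straight segments in $\hat P$ have arbitrarily thin regular neighbourhoods which are subcomplexes of subdivisions with at most $m=Bd$ simplices. Here too $B$ is independent of $d$. This is possible because the cost of subdividing is polynomial in the number of segments. By lemma~\ref{lem:closed}(b) we may fix a bounded $d$ such that
\begin{equation}\label{eq:d}
C\varepsilon m\le d^c\qquad\text{and}\qquad C\varepsilon\le\tfrac12
\end{equation}
for the absolute constants occurring below.

\begin{defin}
A triple $(N',b,\psi)$ is \emph{admissible} if $N'$ is homeomorphic to $N$, $b\subset N'$ is a homotopically non-trivial knot, $\psi:N\to N'$ has degree one, and $\psi^{-1}(b)$ is a union of at most $d^c$ straight segments missing the 1-skeleton of $\hat P$.
\end{defin}

Such a $\psi$ is an isomorphism on $\pi_1$, since $\pi_1N$ is Hopfian. Lemma~\ref{lem:cycle}, applied to $\hat P$ itself, gives an admissible triple $(N,b,\mathrm{id})$.

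\begin{lem}\label{lem:piece}
The exterior of $b$ has a hyperbolic JSJ piece $Y$ whose complement in $N'$ consists of a solid torus $V\supset b$ and of knot exteriors $E_i$ lying in disjoint balls. Pinching each $E_i$ to a solid torus gives a degree one map $N'\to N^*$, with $N^*$ homeomorphic to $N$.

Suppose that $b$ is bounded in a bounded triangulation $T$ of $N'$, and that $Y$ is a subcomplex of a bounded triangulation $T^*$ of $N^*$. Then there is a bounded homeomorphism $(N',T)\to(N^*,T^*)$.
\end{lem}

\begin{proof}
The exterior is irreducible, and each of its JSJ tori compresses in $N'$. So each bounds either a solid torus containing $b$, or a knot exterior that lies in a ball and misses $b$. Call this its small side, and count a tubular neighbourhood of $b$ as small too. A small side has cyclic image in $\pi_1N'$, while its complement carries the whole group. Hence small sides are nested or disjoint. Let $Y$ be the complement of the maximal ones.

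An innermost disc argument compresses some $\partial E_i$ in the complement of all the $E_j$. This encloses $E_i$ in a ball missing the others, and we continue inductively. Pinching turns each ball into another ball, so $N^*\cong N$. Thus $Y$ has a hyperbolic Dehn filling. It is therefore not Seifert fibred, and so it is hyperbolic.

For the second part, make $Y$ bounded in $T$ by proposition~\ref{prop:normal}(a). Theorem~\ref{thm:cusp} and lemma~\ref{lem:discs} give a bounded homeomorphism between the two copies of $Y\cup V$. Take a bounded system of spheres in $Y\cup V$ as in proposition~\ref{prop:normal}(a). The outermost balls that they bound in $N'$ contain all the $E_i$, since otherwise the outer piece would be reducible after capping off. The corresponding spheres bound balls in $N^*$. Keep the homeomorphism outside the balls and extend it boundedly over them.
\end{proof}

Let $Y_0$ be the complement in $Y$ of the standard cusps and of the Margulis tubes about geodesics shorter than a small absolute constant. It has a triangulation whose simplices are $C$-bi-Lipschitz to a standard one \cite{Th}.

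We recall how maps are straightened in $Y$. Let $K$ be a complex of dimension at most three, mapped to $N'-b$. Homotope its vertices out of $Y$, keeping fixed any subcomplex already mapped outside $Y$. The pieces of $N'-b$ cut along $\partial Y$ are aspherical and $\pi_1$-injective. We can therefore arrange that edges follow geodesics in the dual tree and that the preimage of $\partial Y$ is normal.

A cell of the preimage of $Y$ with $j$ normal faces determines $j$ distinct cusp points of $\HH^3$. Collapse the cell onto a $(j-1)$-simplex, sending the normal faces to the vertices, by a map with contractible fibres and at most $C$ linear pieces. Map this simplex projectively onto the ideal simplex spanned by the cusp points. Deep in the cusps, interpolate to the original map. In each simplex of $K$ at most two cells have $j\ge3$.

Apply this to $\psi$ outside a thin neighbourhood of $\psi^{-1}(b)$, using a subdivision $K$ of $\hat P$ of size at most $m$. The set $\psi^{-1}(b)$ is unchanged, and $\psi$ acquires three properties.
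\begin{itemize}
\item[(S1)] The area of the 2-skeleton and the volume of the 3-skeleton in $Y_0$, counted with multiplicity, are at most $Cm$. The same holds in a unit neighbourhood of $Y_0$.
\item[(S2)] Suppose a generic geodesic segment in $Y_0$ meets the image of the 2-skeleton $i$ times, and its endpoints have $i'$ preimages. Then its preimage consists of at most $C(i+i')$ straight segments.
\item[(S3)] Let $U$ be the closure of a component of $N'-Y_0$, and let $\sigma$ be a simplex of $K$. Each component of $\sigma\cap\psi^{-1}(U)$ is contractible, and meets each face of $\sigma$ in a connected or empty set.
\end{itemize}
To see (S3), lift $\sigma$ and fix a lift of $U-b$. Horoballs and tubes are convex. So the preimage is either the pull-back of a convex set in one cell over $Y$, or one cell outside $Y$ together with such pull-backs attached along its normal faces.

We shall often move the vertices of short geodesic segments at random in balls of a small fixed radius. The expected number of intersections of a segment with a surface is then at most $C$ times the nearby area. Likewise the expected number of preimages of a vertex is at most $C$ times the nearby volume.

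The proof of the next lemma adapts an idea of Agol and Liu \cite{AL}.

\begin{lem}\label{lem:model}
For every admissible triple, the triangulation of $Y_0$ extends to a triangulation $T^*$ of $N^*$ of uniformly bounded size, having $Y$ as a subcomplex.
\end{lem}

\begin{proof}
Since $\psi$ is onto, (S1) bounds the volume of $Y_0$ and hence its triangulation. It remains to bound the filling slopes, because a solid torus with bounded slope has a bounded triangulation.

Let $U$ be as in (S3), and let $x,y$ be a basis of $H_1(\partial U)$ of bounded length. The filling slope is the primitive class $px+qy$ that dies in $H_1(U)$. By general position $R=\psi^{-1}(U)$ is a submanifold. The preimages $\xi$ and $\eta$ of $x$ and $y$ have intersection number $\pm1$ in $\partial R$, and $p\xi+q\eta=0$ in $H_1(R)$. The kernel of $H_1(\partial R;\QQ)\to H_1(R;\QQ)$ is isotropic. So $(p,q)$ spans the space of all rational relations between $\xi$ and $\eta$ in $R$.

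Push $x$ and $y$ slightly into $U$ and perturb them at random. By (S1) we may assume that $\xi$ and $\eta$ cross the 2-skeleton of $K$ boundedly often.

By (S3), $H_1(R)$ is computed by the dual complex. This has a 1-cell for each component $F$ of $R$ in a triangle of $K$, and a 2-cell for each component $J$ of $R$ in an edge. Thus $(p,q)$ is a relation exactly when the system
\[
\sum_{J\subset F}\pm u_J=p\,(\xi\cdot F)+q\,(\eta\cdot F)\qquad\text{for all }F
\]
has a solution. Each left side has at most three terms. In each triangle at most one $F$ meets all three sides. So all but boundedly many equations have the form $u_J=\pm u_{J'}$, $u_J=0$ or $0=0$.

Eliminating the other unknowns reduces these simple equations to equations of the same form among the boundedly many unknowns that occur in the remaining ones. We are left with an integer system of bounded size and bounded coefficients. By Cramer's rule the primitive vector $(p,q)$ is bounded.
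\end{proof}

Fix a finite set $\mathcal R$ of null-homotopic edge loops of $\hat P$, and let $\ell$ be $m$ times their total length. For $r\in\mathcal R$, the class of $\psi(r)$ in $\pi_1(N'-b)$ is a product of conjugates of powers of the meridian. Let $\nu(N',b,\psi)$ be the least total number of factors needed for all the loops in $\mathcal R$. Straightening does not change $\nu$.

\begin{lem}\label{lem:descent}
For every admissible triple there is an admissible triple $(N^*,b^*,\psi^*)$ such that $b^*$ is isotopic to a simple cycle in the dual graph of $T^*$, and
\[
\nu(N^*,b^*,\psi^*)\le\tfrac12\big(\nu(N',b,\psi)+\ell\big).
\]
\end{lem}

\begin{proof}
The products that define $\nu$ are realised by planar surfaces in $N'-b$, with at most $C(\nu+\ell)$ triangles in all, whose other boundary curves lie close to $b$. Attach them to $K$ along the loops $r$ and straighten everything together. Cap off the other boundary curves inside $V$. This gives null-homotopies of the loops $\psi(r)$ whose total area in $Y_0$ is at most $C(\nu+\ell)$. Let $\psi^*$ be the straightened $\psi$ followed by the pinch $N'\to N^*$. The pinch changes nothing in $Y_0$.

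Realise the dual graph $\Lambda$ of $Y_0$ with at most $C$ geodesic segments per edge, and perturb it at random. By (S1) and (S2) we can position it so that $\psi^{-1}(\Lambda)$ has at most $Cm$ segments and misses the 1-skeleton, while $\Lambda$ meets the null-homotopies at most $C(\nu+\ell)$ times.

By lemma~\ref{lem:cycle} and Markov's inequality, some simple cycle $b^*\subset\Lambda$, non-trivial in $\pi_1N^*$, accounts for at most a fraction $3\varepsilon$ of both totals. Now use (\ref{eq:d}).
\end{proof}

The subdivision $K$ is discarded after each step. The next one is built afresh from $\hat P$ and the new polygon, so its size is again at most $m$.

\begin{proof}[Proof of theorem~\ref{thm:fill}]
Start with $(N,b,\mathrm{id})$ and apply lemma~\ref{lem:descent} repeatedly, until we reach a triple $(N',b,\psi)$ with $\nu\le2\ell$. Lemma~\ref{lem:model} attaches a triangulation of uniformly bounded size to every triple on the way. By lemma~\ref{lem:piece}, each is related to its predecessor, and the first to $\hat P$, by a uniformly bounded homeomorphism.

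There are boundedly many isomorphism classes of such triangulations. Deleting repetitions, we obtain a bounded homeomorphism from $(N,\hat P)$ to the manifold $(N^*,T^*)$ of the last triple. \emph{Its bound does not depend on $\mathcal R$.}

Lift the given loop to $N$ and carry it to $N^*$. By a bounded homotopy, move it to an embedded geodesic polygon $\gamma\subset Y_0$ with boundedly many short sides. It suffices to fill $\gamma$ in $T^*$.

Straighten $\psi$ and perturb $\gamma$ at random. Then $\psi^{-1}(\gamma)$ is a closed 1-manifold with boundedly many segments. Its components $\gamma_i$ map to $\gamma$ with degrees $j_i$, where $\sum j_i=1$. They are null-homotopic, since $\psi$ and the pinch are isomorphisms on $\pi_1$. Each $\gamma_i$ is homotopic to an edge loop of $\hat P$ by a homotopy that meets $\psi^{-1}(b)$ boundedly often. These edge loops have length at most a bounded number $L$, which again does not depend on $\mathcal R$.

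We may therefore have chosen $\mathcal R$ to be the set of all null-homotopic edge loops of length at most $L$. Then $\ell$ is bounded, and so is $\nu$. In $\pi_1(N'-b)$ each $\gamma^{j_i}$ is now a product of boundedly many conjugates of powers of the meridian. Hence so is $\gamma=\prod\gamma^{j_i}$.

Straightening as in lemma~\ref{lem:descent} gives a null-homotopy of $\gamma$ in $N^*$ with bounded area in $Y_0$. Project it to the 2-skeleton of $Y_0$ from random points of the tetrahedra, which keeps the area bounded. Some point in each triangle of $Y_0$ then has boundedly many preimages.

Let $W$ be the union of the 1-skeleton of $Y_0$ and the filling solid tori. We have shown that in $\pi_1W$ our loop is a product of boundedly many conjugates of boundaries of triangles. The solid tori retract boundedly to their cores, so $W$ is boundedly homotopy equivalent to a graph. In a free group the lengths of the conjugating elements do not affect the number of faces of a van Kampen diagram. So the loop has a bounded null-homotopy in $T^*$.
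\end{proof}

\section{A FINITE COVER}

From now on $M$ is closed. The next proposition is an effective counterpart of the theorem of \cite{G1}.

\begin{prop}\label{prop:bilip}
There is a piecewise smooth $B$-bi-Lipschitz homeomorphism $(\widetilde M,P)\to\HH^3$ at finite distance from $f_P$.
\end{prop}

\begin{proof}
By lemma~\ref{lem:geom}(b), $M$ has a bounded triangulation $G$ that is $B$-bi-Lipschitz to the hyperbolic metric. Write $f$ for $f_P$. Lemma~\ref{lem:closed}(a) and theorem~\ref{thm:fill} give an equivariant $B$-Lipschitz map $\bar f$ from the lifted 2-skeleton of $G$ to $(\widetilde M,P)$, such that $f\bar f$ moves points a bounded distance.

Let $\delta$ be a shortest geodesic, represented by $g\in\Gamma$. In a suitable regular cover $N$ of bounded degree, a component $\hat\delta$ of its preimage has an embedded tube of any prescribed bounded radius. Indeed, two nearby lifts of the axis differ by an element $g^iag^j$, where $a\notin\langle g\rangle$ has bounded displacement. If this element lies in $\pi_1N$, then so does $[a,g]\neq1$. Lemma~\ref{lem:closed}(b) lets us exclude this.

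Let $O\subset N$ be the complement of a tube about $\hat\delta$ whose radius is much larger than both the displacement of $f\bar f$ and the mesh of $G$. It is hyperbolic \cite{Ko}. After a perturbation, $L=f^{-1}(\hat\delta)$ is a $\hat P$-bounded link. The maps $\bar f$ and $f$ induce homomorphisms
\[
\pi_1O\longrightarrow\pi_1(N-L)\longrightarrow\pi_1(N-\hat\delta)
\]
whose composite is an isomorphism. So $\pi_1O$ is a retract of $\pi_1(N-L)$.

This subgroup is freely indecomposable and maps onto $\pi_1N$. It is therefore conjugate into the group of an irreducible summand $N-L_1$, where $L_1$ is a sublink of $L$. Since $O$ is hyperbolic, it is then conjugate into the group of a hyperbolic JSJ piece $Y$ of $N-L_1$. The corresponding cover of $Y$ has a compact core bounded by incompressible tori, so it is a finite cover. A retract of finite index in a torsion-free group is the whole group. Thus $\pi_1Y=\pi_1O$.

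By Mostow--Prasad rigidity there is a homeomorphism $Y\to O$ compatible with the maps to $\pi_1N$. The torus $\partial Y$ does not lie in a ball, so it bounds a solid torus in $N$. The meridians correspond, being the slopes that die in $\pi_1N$.

By proposition~\ref{prop:normal}(a) we may assume that $Y$ is bounded in $\hat P$, and $O$ is isotopic to a submanifold bounded in the lift $\hat G$ of $G$. Theorem~\ref{thm:cusp} and lemma~\ref{lem:discs} give a bounded homeomorphism $(N,\hat P)\to(N,\hat G)$. So these triangulations differ by boundedly many Pachner moves, which yields a $B$-bi-Lipschitz homeomorphism. Compose it with an isometry to make it homotopic to $f$, and lift.
\end{proof}

\section{GEODESICS AND LEAST AREA PLANES}

The homeomorphism just constructed is equivariant only for a subgroup of $\Gamma$. To return to $M$ we use the following results of Gabai \cite{G2}, Gabai--Meyerhoff--Thurston \cite{GMT}, Gabai--Trnkova \cite{GT} and Soma \cite{So}. Let $\delta$ be a shortest geodesic in $M$, let $\delta_0,\delta_1,\dots$ be its lifts, and let $g$ generate the stabiliser of $\delta_0$. Give the annulus $\Omega=S^2_\infty-\partial\delta_0$ its flat metric.

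\begin{thm}\label{thm:gabai}
\begin{itemize}
\item[(a)] There is a non-coalescable insulator family $\{\lambda_{ij}\}$. In particular, the $\lambda_{ij}=\lambda_{ji}$ form an equivariant family of smooth simple closed curves in $S^2_\infty$, and $\lambda_{ij}$ separates $\partial\delta_i$ from $\partial\delta_j$. No three of the $\lambda_{0j}$ together separate the ends of $\Omega$. Modulo $g$, only finitely many of them exceed any given diameter.

For all but finitely many $M$, distinct lifts of $\delta$ are more than $\log3$ apart. One may then take $\lambda_{ij}$ to bound the plane bisecting the common perpendicular of $\delta_i$ and $\delta_j$.
\item[(b)] Let $r$ be any Riemannian metric on $M$. Each smooth simple closed curve in $S^2_\infty$ spans a properly embedded $r$-least area plane, which lies at finite distance from the convex hull of the curve. Such planes are disjoint if their curves are.
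\item[(c)] Choose such planes $\Pi_{ij}$ for the $\lambda_{ij}$ equivariantly. Let $W$ be the intersection of the open sides of the $\Pi_{0j}$ that contain the ends of $\delta_0$. Exactly one component of $W/\langle g\rangle$ contains loops that are non-trivial in $\langle g\rangle$. It embeds in $M$ as an open solid torus whose core is isotopic to $\delta$.
\end{itemize}
\end{thm}

Choose $r$ to be $B$-bi-Lipschitz to the simplicial metric of $P$, with injectivity radius at least $1/B$, and with its curvature and the first derivatives of the curvature bounded. Such a metric is obtained by smoothing a bounded subdivision whose vertex links come from a fixed finite list \cite{CT}. Identify $\widetilde M$ with $\HH^3$ by proposition~\ref{prop:bilip}. This does not affect the sphere at infinity, and it makes $r$ and the hyperbolic metric $B$-bi-Lipschitz.

We need two estimates. The first is an analogue, for embedded discs, of the trapping theorem of Bangert and Lang \cite{BL}.

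\begin{lem}\label{lem:trap}
A plane $\Pi$ as in (b) lies at bounded distance from the convex hull of its curve.
\end{lem}

\begin{proof}
We measure length and area hyperbolically. There is a bounded $\kappa$ with two properties. First, a disc in $\Pi$ has at most $\kappa$ times the area of any disc with the same boundary. Second, by the monotonicity formula, the component of $\Pi\cap B(x,s)$ through a point $x\in\Pi$ has area at least $(s-2)/\kappa$.

Let $H$ be a half-space containing the convex hull, and put $E=\sup_{x\in\Pi}d(x,H)$, which is finite. It suffices to bound $E$. Choose $x\in\Pi$ with $d(x,H)\ge E-1$. Take upper half-space coordinates $(y,z)$ in which $H$ is the outside of the hemisphere of radius $e^E$ about the origin and $x=(0,z_0)$. Then $1\le z_0\le e$. By the definition of $E$, the part of $\Pi$ over the disc $|y|\le e^E/2$ lies above height $1/2$.

Fix a large $s$ and suppose that $(1+3\kappa s)e^s\le e^E/2$. For $1\le t\le1+3\kappa s$ put
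\[
Z_t=\{|y|\le te^s,\ z\le e^s\}.
\]
Its boundary is an open disc, made of a lid of area $\pi t^2$ and a vertical wall. Let $A(t)$ be the area of the component of $\Pi\cap Z_t$ through $x$.

For almost every $t$ this component is a compact planar surface. Its outer boundary curve $c_t$ bounds a disc in $\Pi$ containing the component. Because $\Pi$ is embedded, $c_t$ also bounds a disc $D_t\subset\partial Z_t$. Thus $A(t)\le\kappa\,\mathrm{area}(D_t)$.

On a vertical line of the wall that meets $D_t$, the lowest point of $D_t$ lies on $c_t$, say at height $z(y)$. So the area of $D_t$ in the wall is at most $\int|dy|/z(y)$. This integral is at most $4\pi te^s$. It is also at most the length of $c_t$ in the wall. That length is at most $A'(t)$ by the coarea formula, since $e^{-s}|y|$ has gradient at most one below the lid. Therefore
\[
A(t)\le\kappa(\pi t^2+4\pi te^s)\qquad\text{and}\qquad A(t)\le\kappa(\pi t^2+A'(t)).
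\]
Put $u(t)=A(t)-\kappa\pi(t^2+2\kappa t+2\kappa^2)$. The second inequality says that $u\le\kappa u'$ almost everywhere.

Since $Z_1\supset B(x,s-2)$, we have $A(1)\ge(s-4)/\kappa$. So $u(1)\ge1$ for a sufficiently large bounded $s$. As $A$ is non-decreasing, it follows that $u(1+3\kappa s)\ge e^{3s}$. This contradicts the first inequality. Our supposition was therefore false, and $E$ is bounded.
\end{proof}

Call two disjoint curves at infinity \emph{well separated} if bounded neighbourhoods of their convex hulls meet in a set of bounded diameter. This holds if there are two round circles between the curves whose planes are at least $1/B$ apart.

\begin{lem}\label{lem:gap}
Planes $\Pi$ and $\Pi'$ as in (b), spanning well separated curves, are at least $1/B$ apart.
\end{lem}

\begin{proof}
By lemma~\ref{lem:trap}, the points within distance one of both planes form a set whose diameter is less than some bounded $R$. Let $x\in\Pi$ be at distance $\eta<1$ from $\Pi'$.

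The component of $\Pi\cap B(x,R+1)$ through $x$ has at most $\kappa$ times the area of $\partial B(x,R+1)$. Small intrinsic balls in $\Pi$ have definite area. So a path of bounded length in $\Pi$ joins $x$ to $\partial B(x,R)$.

Both planes are stable, so their second fundamental forms are bounded \cite{Sch}. They are also disjoint. Wherever they are sufficiently close, $\Pi'$ therefore contains a normal graph over a disc of radius $1/B$ in $\Pi$. Its height is a positive solution of a uniformly elliptic linear equation with bounded coefficients.

Apply Harnack's inequality along the path. If $\eta$ is less than a suitable $1/B$, the end of the path is still within distance one of $\Pi'$. This contradicts the choice of $R$.
\end{proof}

\begin{prop}\label{prop:geodesic}
The exterior of $\delta$ is isotopic to a $P$-bounded submanifold of $M$.
\end{prop}

\begin{proof}
Let $D_j\subset\Omega$ be the closed disc bounded by $\lambda_{0j}$. We first find a $g$-invariant family of closed discs $D'_i\subset\Omega$, with finitely many orbits, such that
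\begin{itemize}
\item[(i)] their interiors cover $\Omega$;
\item[(ii)] no three of them together separate the ends of $\Omega$;
\item[(iii)] each $D_j$ lies in some $D'_i$, and their boundaries are well separated.
\end{itemize}

Suppose that the least distance $\rho$ between lifts of $\delta$ exceeds $\log3$. By lemmas~\ref{lem:geom} and~\ref{lem:closed}, $\cosh\rho$ is algebraic of bounded degree and height. Hence $\rho-\log3\ge1/B$. Move each bisecting plane towards $\delta_0$ by $(\rho-\log3)/4$ along the common perpendicular. It remains more than $(\log3)/2$ from $\delta_0$, so its disc subtends an angle less than $2\pi/3$ about $\delta_0$. All but finitely many orbits of these discs are tiny. Replace the tiny ones by finitely many orbits of small round discs which cover $\Omega$ and contain them.

For each of the finitely many remaining manifolds, enlarge the large $D_j$ slightly and treat the tiny ones in the same way. Condition (ii) survives, by compactness. These choices are made once and do not depend on $P$, so they contribute only an absolute constant.

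Span the curves $\partial D'_i$ by least area planes, $g$-equivariantly. Let $X_i$ be the closed side of the $i$-th plane that faces $D'_i$, together with $D'_i$ itself, and put $X=\bigcup X_i$. By (iii) and lemma~\ref{lem:gap}, there is $\eta\geq1/B$ such that $W$ contains the $\eta$-neighbourhood of $\HH^3-X$.

Choose a branch $\theta_i$ of the angular coordinate on each $D'_i$. If $X_i$ meets $X_j$, then $D'_i$ meets $D'_j$ by theorem~\ref{thm:gabai}(b). By (ii), $(\theta_i-\theta_j)/2\pi$ is a constant integer on $D_i'\cap D_j'$, and these integers satisfy the cocycle condition whenever three discs meet pairwise. They therefore define an infinite cyclic cover of $X$ which extends the universal cover of $\Omega$. So the core of $\Omega$ is not null-homologous in $X$.

Take a bounded subdivision of $P$ with mesh less than $\eta$. Let $A$ be the union of the lifted simplices that meet $\HH^3-X$. Then $A\subset W$, and $A/\langle g\rangle$ is compact by (i). If all components of $A$ were compact, a disc spanning the core of $\Omega$ could be diverted around them. This would give a null-homology in $X$. Hence $A/\langle g\rangle$ contains a simple edge cycle that is non-trivial in $\langle g\rangle$.

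By theorem~\ref{thm:gabai}(c), this cycle projects to a $P$-bounded knot $\gamma$, which is homotopically non-trivial in a solid torus $V\subset M$ whose core is isotopic to $\delta$. The exterior of $\gamma$ is irreducible and $\partial V$ is incompressible in it. The manifold $M-\mathrm{int}\,V$ is hyperbolic \cite{Ko}, so it is a JSJ piece of that exterior. Proposition~\ref{prop:normal}(a) makes it bounded.
\end{proof}

Apply proposition~\ref{prop:geodesic} to both $P$ and $Q$, with the same geodesic $\delta$. After isotopies, the exterior of $\delta$ is bounded in both triangulations. Theorem~\ref{thm:cusp} controls this exterior, and lemma~\ref{lem:discs} controls the remaining solid torus. This proves theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}\small
\bibitem{AL} I. Agol and Y. Liu, \emph{Presentation length and Simon's conjecture}, J. Amer. Math. Soc. 25 (2012).
\bibitem{BL} V. Bangert and U. Lang, \emph{Trapping quasiminimizing submanifolds in spaces of negative curvature}, Comment. Math. Helv. 71 (1996).
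\bibitem{CG} D. Calegari and D. Gabai, \emph{Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).
\bibitem{Ca} R. Canary, \emph{A covering theorem for hyperbolic 3-manifolds and its applications}, Topology 35 (1996).
\bibitem{CT} D. Cooper and W. Thurston, \emph{Triangulating 3-manifolds using 5 vertex link types}, Topology 27 (1988).
\bibitem{CL} A. Coward and M. Lackenby, \emph{An upper bound on Reidemeister moves}, Amer. J. Math. 136 (2014).
\bibitem{FMP} R. Frigerio, B. Martelli and C. Petronio, \emph{Complexity and Heegaard genus of an infinite class of compact 3-manifolds}, Pacific J. Math. 210 (2003).
\bibitem{G1} D. Gabai, \emph{Homotopy hyperbolic 3-manifolds are virtually hyperbolic}, J. Amer. Math. Soc. 7 (1994).
\bibitem{G2} D. Gabai, \emph{On the geometric and topological rigidity of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 10 (1997).
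\bibitem{GMT} D. Gabai, G. R. Meyerhoff and N. Thurston, \emph{Homotopy hyperbolic 3-manifolds are hyperbolic}, Ann. of Math. 157 (2003).
\bibitem{GT} D. Gabai and M. Trnkova, \emph{Exceptional hyperbolic 3-manifolds}, Comment. Math. Helv. 90 (2015).
\bibitem{HLP} J. Hass, J. Lagarias and N. Pippenger, \emph{The computational complexity of knot and link problems}, J. ACM 46 (1999).
\bibitem{Ha} A. Hatcher, \emph{On triangulations of surfaces}, Topology Appl. 40 (1991).
\bibitem{JO} W. Jaco and U. Oertel, \emph{An algorithm to decide if a 3-manifold is a Haken manifold}, Topology 23 (1984).
\bibitem{JR} W. Jaco and J. H. Rubinstein, \emph{PL minimal surfaces in 3-manifolds}, J. Differential Geom. 27 (1988).
\bibitem{JT} W. Jaco and J. Tollefson, \emph{Algorithms for the complete decomposition of a closed 3-manifold}, Illinois J. Math. 39 (1995).
\bibitem{KP} T. Kalelkar and A. Phanse, \emph{An upper bound on Pachner moves relating geometric triangulations}, arXiv:1902.02163.
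\bibitem{Ko} S. Kojima, \emph{Isometry transformations of hyperbolic 3-manifolds}, Topology Appl. 29 (1988).
\bibitem{Ku} G. Kuperberg, \emph{Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization}, Pacific J. Math. 301 (2019); arXiv:1508.06720.
\bibitem{La} M. Lackenby, \emph{A polynomial upper bound on Reidemeister moves for each link type}, arXiv:2602.09923.
\bibitem{Mat} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, 2007.
\bibitem{M1} A. Mijatovi\'c, \emph{Simplifying triangulations of $S^3$}, Pacific J. Math. 208 (2003).
\bibitem{M2} A. Mijatovi\'c, \emph{Triangulations of Seifert fibred manifolds}, Math. Ann. 330 (2004).
\bibitem{M3} A. Mijatovi\'c, \emph{Triangulations of fibre-free Haken 3-manifolds}, Pacific J. Math. 219 (2005).
\bibitem{M4} A. Mijatovi\'c, \emph{Simplicial structures of knot complements}, Math. Res. Lett. 12 (2005).
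\bibitem{Pa} U. Pachner, \emph{P.L. homeomorphic manifolds are equivalent by elementary shellings}, European J. Combin. 12 (1991).
\bibitem{Sch} R. Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Ann. of Math. Stud. 103 (1983).
\bibitem{Sc} J. Scull, \emph{The homeomorphism problem for hyperbolic manifolds I}, arXiv:2108.00779.
\bibitem{So} T. Soma, \emph{Existence of least area planes in hyperbolic 3-space with co-compact metric}, Topology 43 (2004).
\bibitem{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.
\end{thebibliography}

\end{document}
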